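\documentclass[10pt]{amsart}
\usepackage{palatino,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Spr}{\mathsf{Spr}}
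\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\reg}{\mathrm{reg}}
\numberwithin{equation}{section}

\begin{document}

\title{A Picard--Lefschetz formula for symplectic Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symplectic Galois group of a conical symplectic resolution acts on the cohomology of its fibres, extending Springer's action of the Weyl group. We give a Picard--Lefschetz formula for this action, and more generally for parallel transport across any flop of symplectic resolutions. On each fibre, transport is induced by an antiholomorphic isomorphism. On the summand of the Springer sheaf belonging to a leaf of codimension $2c$, it is therefore $(-1)^c$ times a bijection of irreducible components. The formula holds in all cohomological degrees for every extremal birational contraction of a projective hyperk\"ahler manifold. We deduce that transport to the opposite chamber permutes the top-dimensional components of a fibre up to sign, and that these components carry wall-crossing bijections satisfying the cactus relations.
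\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symplectic variety and $\pi\colon Y\to X$ a \emph{symplectic resolution}, so that the form on the smooth locus of $X$ extends to a symplectic form on $Y$. The simplest example is a surface with a node. After a base change, its smoothing has two simultaneous resolutions. Comparing them gives the Picard--Lefschetz reflection, which negates the class of the exceptional curve and fixes its orthogonal complement. For the nilpotent cone of a semisimple Lie algebra, the same comparison gives Springer's representations of the Weyl group.

Markman \cite{M1} and Namikawa \cite{Na3} attached a finite reflection group $W$ to any projective or conical symplectic resolution. McGerty and Nevins \cite{MN}, who call $W$ the \emph{symplectic Galois group}, showed in the conical case that it acts on the Springer sheaf $\Spr=\pi_*\Q_Y[\dim Y]$, and hence on the cohomology of all fibres. As they observe, the construction gives little explicit information about the action, even of a simple reflection. The situation for compact hyperk\"ahler manifolds is similar. Birational models are related by a parallel transport operator \cite{Hu}, and exceptional divisors give monodromy involutions \cite{M2}. These operators are understood on $H^2$. In higher degrees they have, as far as we know, been computed only for particular kinds of contraction.

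\vspace{.7em}

In this paper we prove a formula for all of these operators at once. It requires no assumption on the singularities or on the fibres.

\vspace{.7em}

To state it, consider a \emph{symplectic flop} $\cY_+\to\cX\leftarrow\cY_-$ (Definition \ref{def:flop}). This is a one-parameter smoothing of $X$ with two simultaneous resolutions having opposite relative polarisations. The central fibres $\pi_\pm\colon Y_\pm\to X$ may be isomorphic, as happens for a reflection. Put $F^\pm_x=\pi_\pm^{-1}(x)$. Nearby cycles give a \emph{transport} isomorphism $\Phi\colon\Spr_+\to\Spr_-$, together with isomorphisms $\Phi_x\colon H_*(F_x^+,\Z)\to H_*(F_x^-,\Z)$.

For a symplectic leaf $S$ of codimension $2c(S)$, let $\Sigma^\pm_S\to S$ be the finite covering whose fibre at $x$ is the set of components of $F_x^\pm$ of dimension $c(S)$. The decomposition theorem gives canonically
\begin{equation}\label{eq:decomposition}
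\Spr_\pm=\bigoplus_S \IC\big(S,\Q[\Sigma_S^\pm]\big).
\end{equation}

\begin{theorem}[Theorems \ref{thm:conjugation} and \ref{thm:PL}]\label{intro:main}
For every symplectic flop of a symplectic variety $X$, the following hold.
\begin{enumerate}
\item For each $x\in X$ there is an antiholomorphic isomorphism $j_x\colon F_x^+\to F_x^-$ such that $\Phi_x=(j_x)_*$ on integral homology.
\item There are unique isomorphisms of coverings $\sigma_S\colon\Sigma_S^+\to\Sigma_S^-$ such that
\[
\Phi=\bigoplus_S\,(-1)^{c(S)}\,\IC(\sigma_S).
\]
\end{enumerate}
\end{theorem}

\noindent
For a node, part (2) is the classical Picard--Lefschetz formula. In general it reduces transport to finitely many bijections of finite sets. When each $\Sigma_S^\pm$ has degree at most one, only the signs remain. The action of any element of $W$ is a composite of transports across flops, so the theorem describes the symplectic Springer action one wall at a time. It also describes the operators of Huybrechts and Markman on the whole cohomology ring (Corollary \ref{cor:compact}).

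Now let $X$ be conical. Each chamber $C$ of Namikawa's hyperplane arrangement gives a resolution $Y_C$, and there are transports $\Phi^{C,C'}$ between any two of them. Fix $x\in X$. The dimension $d$ of the fibre of $Y_C$ over $x$ does not depend on $C$, and we let $B(C)$ be the set of its $d$-dimensional components. A face $\ff$ of $C$ determines a contraction $p\colon Y_C\to Y_\ff$ and a chamber $C^\ff$ opposite to $C$ through $\ff$.

\begin{theorem}[Theorems \ref{thm:components} and \ref{thm:cactus}]\label{intro:cactus}
\mbox{}
\begin{enumerate}
\item The operator $(-1)^d\,\Phi^{C,-C}$ carries the basis $B(C)$ of top homology onto the basis $B(-C)$. In particular, if $w\in W$ and $wC=-C$, then $(-1)^dw$ permutes $B(C)$.
\item For every face $\ff$ there is a bijection $\xi\colon B(C)\to B(C^\ff)$ such that
\[
\Phi^{C,C^\ff}[Z]=(-1)^{d-\dim p(Z)}[\xi Z]
\]
modulo components whose image in $Y_\ff$ is strictly contained in $p(Z)$.
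\item These bijections satisfy the cactus relations.
\end{enumerate}
\end{theorem}

The proof starts from a familiar fact about hyperk\"ahler quotients of vector spaces \cite{Kr,Nak}. Unit quaternions rotate the moment map parameter, and a rotation which reverses its real part also reverses the complex structure. A general symplectic resolution has no such presentation. We realise its flop locally as a variation of GIT quotients of a symplectic cone $V$ of dimension $\dim X+2$, using Kaledin's symplectic structure on the torsor over a twistor deformation \cite{Ka2}.

We then use in an essential way two recent theorems which continue the programme of Namikawa and Odaka \cite{NO}. Xu and Zhuang \cite{XZ} prove that symplectic singularities are conical, and Odaka \cite{O} that they carry hyperk\"ahler cone metrics. The metric lives only on the smooth locus and is incomplete, so the rotation is at first only infinitesimal. We show that for our cone it integrates wherever the moment map is nonzero, and this suffices to compute transport. Quaternionic symmetries of symplectic cones are studied under further hypotheses in \cite{NO,Ko}.

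For the Springer resolution, formulas for simple reflections go back to Kazhdan--Lusztig \cite{KL} and Hotta \cite{Ho}. The counterpart of Theorem \ref{intro:cactus}(1) for Kazhdan--Lusztig bases is well known \cite{BZ,St,Lu}. Cactus relations for crystals are due to Henriques and Kamnitzer \cite{HK}. Losev \cite{Lo} obtained them from wall-crossing functors on category $\cO$, and proposed an extension to quantized symplectic resolutions. Our bijections act on components instead of simple modules, and need neither a quantization nor a Hamiltonian torus action.

\begin{convention}
Varieties are complex, sheaves of abelian groups are taken in the classical topology, and their direct images are derived. Homology has integer coefficients unless others are shown.
\end{convention}

\section{Symplectic resolutions and their flops}

\subsection{Flops and Transport}
Let $X$ be a symplectic variety, and let $t\colon\cX\to\Delta$ be a flat morphism from a complex space to a disc, with central fibre $X$. A \emph{simultaneous resolution} is a proper morphism $\Pi\colon\cY\to\cX$ with the following properties: it is an isomorphism away from $X^\sing$, the map $\cY\to\Delta$ is smooth and carries a relative symplectic form, and the central fibre $\pi\colon Y\to X$ is a symplectic resolution. Since $X$ has rational singularities, Nakayama's lemma gives, near $X$,
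\begin{equation}\label{eq:rational}
\Pi_*\cO_\cY=\cO_\cX,\qquad R^i\Pi_*\cO_\cY=0\quad(i>0).
\end{equation}

Nearby cycles commute with proper direct images, so the nearby cycles of $\Z_\cX$ are canonically $\pi_*\Z_Y$. Two simultaneous resolutions $\cY_\pm$ therefore give an isomorphism
\[
\Phi\colon\pi_{+*}\Z_{Y_+}\longrightarrow\pi_{-*}\Z_{Y_-},
\]
which we call \emph{transport}. Concretely, let $B$ be a small closed ball about $x$ in $\cX$, and let $M=B\cap\cX_t$ with $t\ne0$ small be the Milnor fibre. The inclusions of $M$ and of $F_x^\pm$ in $\Pi_\pm^{-1}(B)$ are homotopy equivalences. We write $\Phi_x$ for the composite
\[
H_*(F_x^+)\cong H_*(M)\cong H_*(F_x^-),
\]
and also for its counterpart in cohomology, which is the stalk of $\Phi$.

\begin{definition}\label{def:flop}
The pair $\cY_+\to\cX\leftarrow\cY_-$ is a \emph{symplectic flop} of $X$ if for each $x\in X$ there is a class $h\in H^2(F_x^+,\Z)$ such that both $h$ and $-\Phi_x(h)$ are ample.
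\end{definition}

\subsection{Deformations and Chambers}
For the rest of this section $X$ is conical and has a projective symplectic resolution $Y$. Let $\ell>0$ be the weight of the symplectic form. Put $\fh=H^2(Y,\C)$, and let $\fX\to\fh$ be the pull-back of the universal Poisson deformation of $X$ along $\fh\to\fh/W$.

\begin{theorem}[\cite{Na3,Na4}]\label{thm:Namikawa}
There is a finite arrangement $\mathcal A$ of rational hyperplanes in $\fh$, and for each of its chambers $C\subset\fh_\R$ a projective $\Gm$-equivariant morphism $\fY_C\to\fX$, with the following properties.
\begin{enumerate}
\item The map $\fY_C\to\fh$ is smooth and topologically trivial, and carries a relative symplectic form $\omega$. Both $\omega$ and the linear functions on $\fh$ have weight $\ell$. The fibre over $\lambda$ is a symplectic resolution of $\fX_\lambda$, and equals $\fX_\lambda$ if $\lambda$ is \emph{regular}, that is, lies on no hyperplane of $\mathcal A$.
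\item The period map $\lambda\mapsto[\omega_\lambda]$ identifies $\fh$ with $H^2(\fY_C,\C)$, the subspace $\fh_\Q$ with $\operatorname{Pic}(\fY_C)\otimes\Q$, and $C$ with the ample cone.
\item Every projective symplectic resolution of $X$ occurs as a central fibre $Y_C$. The action of $w\in W$ on $\fX$ is trivial on $X$ and carries $\fY_C$ to $\fY_{wC}$.
\end{enumerate}
\end{theorem}

Each $\fY_C\to\fX$ is an isomorphism over the locus $\fX^\circ$ where $\fX\to\fh$ is smooth. Write $F_x^C$ for its fibre over $x\in X$. The contracting action and topological triviality show that, for regular $\lambda$, the inclusions
\[
F_0^C\subset Y_C\subset\fY_C\supset\fX_\lambda
\]
induce isomorphisms on homology. Passing through $\fX_\lambda$ we obtain
\[
\overline\Phi{}^{C,C'}\colon H_*(\fY_C)\longrightarrow H_*(\fY_{C'}).
\]
This map does not depend on $\lambda$, because the regular locus is connected. The corresponding map on $H^2$ fixes every $[\omega_\lambda]$, so it is the identity of $\fh$. In particular, the strict transform of a line bundle of class $\theta\in\fh_\Q$ again has class $\theta$.

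\begin{lemma}\label{lem:compact}
Let $M\subset\fX^\circ$ be a compact subset of a single fibre of $\fX\to\fh$. Then $\overline\Phi{}^{C,C'}$ intertwines the maps from $H_*(M)$ to $H_*(\fY_C)$ and $H_*(\fY_{C'})$.
\end{lemma}
\begin{proof}
For a regular fibre this is the definition. In general, since $\fX^\circ\to\fh$ is a submersion and $M$ is compact, a small isotopy inside $\fX^\circ$ moves $M$ into a regular fibre.
\end{proof}

\subsection{The Springer Action as a Composite of Flops}\label{sec:faces}
Restrict the families $\fY_C$ to a line in $\fh$ spanned by a regular element. They become simultaneous resolutions of one smoothing of $X$, and we obtain transports $\Phi^{C,C'}$ satisfying
\begin{equation}\label{eq:cocycle}
\Phi^{C',C''}\,\Phi^{C,C'}=\Phi^{C,C''}.
\end{equation}
The maps $\Phi_x^{C,C'}$ do not depend on the line. Indeed, by Ehresmann's theorem the preimage in $\fY_C$ of a small ball $B$ about $x$ is a trivial bundle near $0\in\fh$. So the Milnor fibres $B\cap\fX_\lambda$ form a bundle over the connected set of small regular $\lambda$.

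An element $w\in W$ acts on $H_*(F_x^C)$ by $\Phi_x^{wC,C}\circ w_*$. This carries a cycle in the Milnor fibre over $\lambda$ to the fibre over $w\lambda$, and then moves it back along a path. It is thus the monodromy of $\fX/W\to\fh/W$, which is the symplectic Springer action by \cite[\S4.2]{MN}.

Let $\ff$ be a relatively open face of $\overline C$. We denote by $C^\ff$ the chamber separated from $C$ by exactly those hyperplanes which contain $\ff$. For the smallest face, $C^\ff=-C$.

A rational class $\theta_0\in\ff$ is nef on $\fY_C$ and on $\fY_{C^\ff}$, hence semiample by the base point free theorem. The two section rings coincide and define a common contraction $\fY_\ff$. By Kawamata--Viehweg vanishing, its central fibre is the contraction $Y_\ff$ of $Y_C$ defined by $\theta_0$. This is a symplectic variety, projective over $X$.

\begin{lemma}\label{lem:face}
Over a regular line, $\fY_C\to\fY_\ff\leftarrow\fY_{C^\ff}$ is a symplectic flop of $Y_\ff$. The direct image on $X$ of its transport is $\Phi^{C,C^\ff}$.
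\end{lemma}
\begin{proof}
Take an integral class $\theta\in C$. For small $\varepsilon>0$ we have $\theta_0-\varepsilon\theta\in C^\ff$, while $\theta_0$ vanishes on fibres over $Y_\ff$. So on these fibres $\theta$ is ample for $Y_C$ and $-\theta$ is ample for $Y_{C^\ff}$. The second claim holds because nearby cycles commute with proper direct images.
\end{proof}

Any two chambers are joined by a sequence of wall-crossings. By \eqref{eq:cocycle}, the action of every $w\in W$ is therefore a composite of transports across flops.

\section{Hyperk\"ahler geometry of a conical flop}

This section proves the main theorem at the vertex of a cone.

\begin{theorem}\label{thm:conical}
Let $X$ be conical and $C$ a chamber. There is an antiholomorphic diffeomorphism $j\colon Y_C\to Y_{-C}$ such that $j(F_0^C)=F_0^{-C}$ and $\overline\Phi{}^{C,-C}=j_*$.
\end{theorem}

We may assume that $X$ is singular, of dimension $2n$. Choose a $\Gm$-equivariant line bundle $\cL$ on $\fY_C$ of class $\theta\in C$. Throughout this section $\cX$ and $\cY_\pm$ are the restrictions of $\fX$ and $\fY_{\pm C}$ to the line $\C\theta$, and $t$ is a linear coordinate on that line. The varieties $\cY_\pm$ are isomorphic in codimension one, and the strict transform of $\cL$ on $\cY_-$ is antiample. Let
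\[
P_\pm=\Spec_{\cY_\pm}\bigoplus_{m\in\Z}\cL^m
\]
be the associated torsors under $T=\C^*$. We let $T$ act so that $f(\tau z)=\tau^mf(z)$ when $f$ is a section of $\cL^m$, and write $e$ for the holomorphic vector field generating this action.

\subsection{A Symplectic Cone}
The first lemma is an algebraic form of \cite[Lemma 2.2]{Ka2}.

\begin{lemma}\label{lem:form}
After rescaling $t$, there is a $T$-invariant symplectic form $\Omega$ on $P_+$, homogeneous for $\Gm$, with $\iota_e\Omega=-dt$.
\end{lemma}
\begin{proof}
Let $H=H^2_{dR}(\cY_+/\mathbb A^1)$. Its weights are bounded below, because the groups $H^q(\Omega^p_{\cY_+/\mathbb A^1})$ are finitely generated graded $\C[\cX]$-modules. It follows that $H$ has no $t$-torsion. Indeed, suppose $a\neq0$ is homogeneous and $ta=0$. The Gauss--Manin connection satisfies $t\,\partial_t^ka=-k\,\partial_t^{k-1}a$, so all the $\partial_t^ka$ are nonzero, and their weights tend to $-\infty$.

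On each fibre, the class of $\omega$ is a fixed nonzero multiple of $t\,c_1(\cL)$. Over $t\ne0$ the family is trivialised by $\Gm$ after a finite base change, so the same equality holds in $H[t^{-1}]$, and hence in $H$. As $H^1(\cY_+,\cO)=0$, it already holds in the hypercohomology of $\Omega^{\ge1}_{\cY_+/\mathbb A^1}$.

Let $z_i$ be generators of $\cL$ on an affine cover. After rescaling $t$, the last equality says that there are relative $1$-forms $\alpha_i$ with
\[
d\alpha_i=\omega,\qquad \alpha_j-\alpha_i=t\,d\log(z_i/z_j).
\]
The forms $\alpha_i+t\,d\log z_i$ glue to a $T$-invariant relative form on $P_+$. The obstruction to lifting it to a $T$-invariant absolute form $\beta$ lies in $H^1(\cY_+,\cO)=0$. We have $\beta(e)=t$, and the relative differential of $\beta$ is $\omega$. Both properties persist when $\beta$ is replaced by its component of weight $\ell$.

Put $\Omega=d\beta$. Cartan's formula gives $\iota_e\Omega=-dt$. A vector in the kernel of $\Omega$ is therefore tangent to a level set of $t$. On that level set $\Omega$ is the pull-back of $\omega$, so the vector is a multiple of $e$. It is zero because $dt$ vanishes nowhere.
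\end{proof}

Set $R=\Gamma(P_+,\cO)=\Gamma(P_-,\cO)=\bigoplus_mR_m$, with $R_m=H^0(\cY_\pm,\cL^m)$. The subrings $R_{\ge0}$ and $R_{\le0}$ are section rings of ample bundles, so $R$ is finitely generated. Let $V=\Spec R$. It is a normal variety of dimension $2n+2$, with $V/\!/T=\cX$. By ampleness, $P_+$ is the open subset where some element of $R_{>0}$ is nonzero, and $P_-$ is the corresponding subset for $R_{<0}$. The complement of $P_+\cup P_-$ is the fixed locus $V^T$.

\begin{prop}\label{prop:cone}
Every point of $V$ over $\cX\smallsetminus X^\sing$ lies in $P_+\cap P_-$. The pair $(V,\Omega)$ is a symplectic variety, and is conical for a one-parameter subgroup of $T\times\Gm$.
\end{prop}
\begin{proof}
Over $\cX\smallsetminus X^\sing$ the direct image of $\cL$ is invertible. As $\cX$ is affine, at each point of this set some product $fg$ with $f\in R_1$ and $g\in R_{-1}$ is nonzero. This proves the first claim.

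It follows that $V^T$ embeds in $X^\sing$, and so has codimension at least four in $V$. It also follows that $P_-\smallsetminus P_+$ has codimension at least two. Hence $\Omega$ extends to $V^\reg$. The extension is nondegenerate, since its degeneracy locus would be a divisor. As $V^\sing\subset V^T$ has codimension at least four, Flenner's theorem \cite{Fl} extends every $2$-form on $V^\reg$ to a resolution. Thus $V$ is symplectic.

The fibre $F_0^C$ has positive dimension and $\cL$ is ample on it. So for $m\ne0$, all products in $R_mR_{-m}$ vanish at $0\in\cX$. There is therefore a point $o\in V^T$ over $0$, and it is fixed by $T\times\Gm$. Choose generators of $R$ which are eigenfunctions for $T\times\Gm$ and vanish at $o$. Invariant functions are constant, so no nontrivial monomial in the generators has weight zero. Hence some one-parameter subgroup acts with positive weight on all of them. The weight of $\Omega$ is then positive, because $V$ has canonical singularities.
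\end{proof}

\subsection{The Metric}
We use the following existence theorem.

\begin{theorem}[Xu--Zhuang \cite{XZ}, Odaka \cite{O}]\label{thm:metric}
Let $(V,\Omega)$ be a conical symplectic variety with vertex $o$. Let $\mathbb T$ be a torus acting on $V$ which contains the contracting subgroup and has $\Omega$ as an eigenvector. After enlarging $\mathbb T$, there are a real one-parameter subgroup $(\delta_s)_{s>0}$ of $\mathbb T$, acting with positive real weights on the ideal of $o$, and a K\"ahler metric $g$ on $V^\reg\smallsetminus\{o\}$, with the following properties.
\begin{enumerate}
\item The metric is invariant under the maximal compact subgroup of $\mathbb T$, and $\Omega$ is parallel.
\item The generator $E$ of $\delta_s$ satisfies $\nabla E=\operatorname{id}$.
\item We have $\kappa^{-1}r_0\le|E|_g\le\kappa r_0$ for a constant $\kappa$ and a continuous proper function $r_0\colon V\to\R_{\ge0}$ which is positive away from $o$ and satisfies $r_0\circ\delta_s=s\,r_0$.
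\end{enumerate}
\end{theorem}

In detail, \cite[Theorem 6.2]{XZ} identifies $(V,\Omega)$ equivariantly with its K-semistable degeneration, whose Reeb field gives $\delta_s$. This cone is K-polystable by \cite[Theorem 1.2]{O}. Its Ricci-flat cone metric and the estimate (3) are described in \cite[Lemma 2.1]{O}. The form $\Omega$ has weight two, and is parallel by \cite[Theorem 1.1]{O}.

We apply the theorem to our cone, with $\mathbb T$ containing the image of $T\times\Gm$. Let $I$ be the complex structure and write $\operatorname{Re}\Omega=g(N\cdot,\cdot)$. Then $N$ is parallel, skew and invertible, and it anticommutes with $I$. Put $D=(-N^2)^{1/2}$ and replace $g$ by $g(D\cdot,\cdot)$. Since $D$ is parallel, the Levi-Civita connection is unchanged and (2) and (3) still hold. The new metric is hyperk\"ahler, with $J=D^{-1}N$ and $K=IJ$. Writing $\omega_A=g(A\cdot,\cdot)$, we have
\[
\Omega=\omega_J+i\omega_K.
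\]
The circle $S^1\subset T$ preserves $g$, $I$, $J$, $K$ and $E$.

Let $u$ generate the action of $\R_{>0}\subset T$, so that $v=Iu$ generates the action of $S^1$. Define
\[
\varphi=\tfrac12\,g(E,E),\qquad \mu_A=\tfrac12\,g(AE,v),\qquad \mu=(\mu_I,\mu_J,\mu_K).
\]
The form $\iota_E\omega_A$ is $S^1$-invariant and has differential $2\omega_A$. Hence $d\mu_A=-\iota_v\omega_A$. This gives
\begin{equation}\label{eq:moment}
\mu_J+i\mu_K=it,\qquad u(\varphi)=2\mu_I,\qquad u(\mu_I)=g(u,u).
\end{equation}
For the first equation, both sides have differential $i\,dt$, and both tend to zero along $\delta_sz$ as $s\to0$. By the other two, the nonnegative function
\[
f_z(\rho)=\varphi(\exp(\rho)\,z),\qquad \rho\in\R,
\]
is convex with derivative $2\mu_I(\exp(\rho)\,z)$. It is strictly convex if $z\notin V^T$.

\begin{lemma}\label{lem:KN}
If $\pm\mu_I(z)>0$ then $z\in P_\pm$. Conversely, for $z\in P_\pm$ and $a>0$ there is a unique $\rho$ with $\mu_I(\exp(\rho)\,z)=\pm a$.
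\end{lemma}
\begin{proof}
We treat the upper sign. If $z\notin P_+$, then $\exp(\rho)\,z$ stays bounded as $\rho\to+\infty$. So does $f_z$, and convexity forces $f_z'\le0$.

If $z\in P_+$, some regular function grows exponentially along $\exp(\rho)\,z$. Every regular function is a finite sum of $\delta_s$-homogeneous ones, and so by (3) is bounded by a multiple of a power of $1+\varphi$. Hence $f_z$ grows at least exponentially, and $f_z'\to+\infty$ as $\rho\to+\infty$. Since $f_z\ge0$, the limit of $f_z'$ at $-\infty$ is at most zero. As $f_z'$ is strictly increasing, the claim follows.
\end{proof}

The next lemma takes the place of completeness of the metric. It is here that we use the fact that the singular points of $V$ are fixed by $T$.

\begin{lemma}\label{lem:proper}
For $a,b>0$, the subset $\{\varphi\le a,\ |\mu|\ge b\}$ of $V^\reg\smallsetminus\{o\}$ is compact.
\end{lemma}
\begin{proof}
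By (3) the subset is relatively compact in $V$. Let $z_k\to z$ be a convergent sequence of its points. If $z\in P_+\cup P_-$, then $z$ belongs to the subset by continuity.

Suppose instead that $z\in V^T$. Then $t(z_k)\to0$. Choose a bound $a'$ for $\varphi$ near $z$, which is possible by (3). For any fixed $\rho>0$, both sequences $\exp(\pm\rho)\,z_k$ tend to $z$, so $f_{z_k}(\pm\rho)\le a'$ for large $k$. Convexity and nonnegativity give $|f_{z_k}'(0)|\le a'/\rho$. As $\rho$ is arbitrary, $\mu_I(z_k)\to0$. By \eqref{eq:moment} this contradicts $|\mu(z_k)|\ge b$.
\end{proof}

\subsection{Rotating the Moment Map}

\begin{proof}[Proof of Theorem \ref{thm:conical}]
Consider the vector field $\eta=JE$. Since $\nabla\eta=J$, it is a Killing field. It preserves $\varphi$ and commutes with $E$ and $v$. For a parallel endomorphism $A$ we have $L_\eta A=AJ-JA$, so
\[
L_\eta I=2K,\qquad L_\eta J=0,\qquad L_\eta K=-2I.
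\]
The components of $\mu$ satisfy the same equations. In particular $\eta$ preserves $|\mu|$, and by Lemma \ref{lem:proper} its flow $\psi_s$ exists for all time on the open set $\{\mu\ne0\}$. If $\mu(z)=(a,0,0)$, then
\begin{equation}\label{eq:rotation}
\mu(\psi_sz)=(a\cos2s,\ 0,\ -a\sin2s).
\end{equation}
Moreover $\psi_{\pi/2}^*I=-I$.

Let $Q_\pm=\{t=0,\ \pm\mu_I>0\}$. By Lemma \ref{lem:KN} this is an open subset of the central fibre of $P_\pm$, and $Q_\pm\to Y_\pm$ is a surjective holomorphic submersion. Its fibres are connected, with tangent spaces spanned by $v$ and $Iv$. The map $\psi_{\pi/2}\colon Q_+\to Q_-$ is an antiholomorphic diffeomorphism preserving $v$. It therefore descends to an antiholomorphic diffeomorphism $j\colon Y_+\to Y_-$.

The dilations $\delta_s$ preserve $Q_\pm$ and commute with $T$ and with $\psi_{\pi/2}$. So they act on $Y_\pm$ and commute with $j$. They act on $X$ with positive weights, so the fibres over $0$ consist exactly of the points with relatively compact $\delta$-orbit. Hence $j(F_0^C)=F_0^{-C}$.

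It remains to compute transport. By Lemma \ref{lem:KN}, $Y_+$ is homeomorphic to $\mu^{-1}(1,0,0)/S^1$. Let $\mu(z)=(1,0,0)$. By \eqref{eq:moment} and \eqref{eq:rotation}, we have $t(\psi_{\pi/4}z)=-1$. Lemma \ref{lem:KN} and Proposition \ref{prop:cone} now show that
\[
\psi_sz\in P_+\ \text{ for } 0\le s\le\pi/4,\qquad
\psi_sz\in P_-\ \text{ for } \pi/4\le s\le\pi/2.
\]
Thus $\psi_{\pi/4}$ induces a continuous map $k$ from $Y_+$ to the regular fibre $\cX_{-1}$. The first half of the flow is a homotopy inside $\cY_+$ from the inclusion of $Y_+$ to $k$. The second half is a homotopy inside $\cY_-$ from $k$ to $j$. By the definition of $\overline\Phi{}^{C,-C}$, this map equals $j_*$.
\end{proof}

\section{The Picard--Lefschetz formula}

\subsection{Conical Models of Flops}
Now let $\cY_+\to\cX\leftarrow\cY_-$ be a symplectic flop of an arbitrary symplectic variety $X$, and let $x\in X$.

\begin{prop}\label{prop:model}
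There are a conical symplectic variety $X_0$ with a projective symplectic resolution, a chamber $C$ for $X_0$, and a holomorphic arc $\gamma\colon(\Delta,0)\to(\fh,0)$ with the following property. There is an isomorphism of germs $(\cX,x)\cong(\gamma^*\fX,0)$ over $\Delta$ which lifts to isomorphisms $\cY_\pm\cong\gamma^*\fY_{\pm C}$ over these germs.
\end{prop}
\begin{proof}
Write $F=F_x^+$, and take $h$ as in Definition \ref{def:flop}. By \eqref{eq:rational} and the exponential sequence, $h$ is the class of a line bundle $\cL$ on a neighbourhood of $F$ in $\cY_+$. This bundle is relatively ample near $x$. Its strict transform on $\cY_-$ has class $\Phi_x(h)$, so is relatively antiample. We are free to replace $\cL$ by a positive power.

\emph{Step 1: the central fibre.} By \cite[Theorem 1.2]{XZ} and the analytic Darboux theorem in the appendix to that paper, the analytic symplectic germ $(X,x)$ is that of a conical symplectic variety $X_0$ at its vertex. We show that $Y_+$ extends to a resolution of $X_0$.

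Choose an equivariant $\Q$-factorial terminalization $Y'\to X_0$ and an equivariant projective resolution $Y''\to Y'$. Let $F''\subset Y''$ be the fibre over $0$. Over the germ, $Y_+$ and $Y'$ are both crepant and terminal, so they are isomorphic in codimension one. A divisor representing $\cL|_{Y_+}$ thus has strict transforms $D'$ and $D''$ on the germs of $Y'$ and $Y''$.

The contracting action gives $H^2(Y'',\Q)=H^2(F'',\Q)$. This Hodge structure is pure of weight two, since $Y''$ is smooth and $F''$ is projective. The class of $D''$ is a Hodge class in it, and lifts to a rational Hodge class on a smooth compactification of $Y''$. By the Lefschetz $(1,1)$ theorem, a multiple of $D''$ has the same class as an algebraic divisor. Since $X_0$ has rational singularities, the two are linearly equivalent near $F''$.

After passing to a multiple, we may therefore take $D'$ to be an algebraic divisor on $Y'$. Its section ring is finitely generated \cite{BCHM}. The $\Proj$ of this ring is a $\Gm$-variety, projective over $X_0$, which agrees with $Y_+$ over the germ. It is smooth and symplectic near the central fibre, hence everywhere. By Theorem \ref{thm:Namikawa} it is some $Y_C$. After passing to a further power, $\cL|_{Y_+}$ is the restriction of a line bundle $\cL'$ on $\fY_C$ whose class lies in $C$.

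\emph{Step 2: the formal deformation.} The relative de Rham complex of $\cY_+$, restricted to $F$, resolves the constant sheaf $\C\{t\}$. The relative symplectic form therefore has a period
\[
\gamma\in H^2(F,\C)\otimes\C\{t\}=\fh\otimes\C\{t\}.
\]
We have $\gamma(0)=0$, because the form on $Y_C$ is exact. The family $\cY'=\gamma^*\fY_C$ has the same central fibre near $F$, and the same period. Put $\cX'=\gamma^*\fX$.

Following \cite{KV}, we construct compatible isomorphisms modulo $t^m$ between the germs of $\cY_+$ and $\cY'$ along $F$, preserving $t$ and the relative forms. We start from the identity modulo $t$. By Darboux's theorem, an isomorphism modulo $t^m$ lifts locally to one modulo $t^{m+1}$. Two lifts differ by $1+t^m\zeta$, where $\zeta$ is a symplectic vector field on $Y_+$. The obstruction to a global lift thus lies in $H^1(F,\cO_{Y_+}/\C)$, which embeds in $H^2(F,\C)$ because $H^1(F,\cO_{Y_+})=0$. Writing the two periods as \v Cech cocycles shows that the image of the obstruction is, up to sign, the coefficient of $t^m$ in their difference. So the obstruction vanishes.

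The vanishing of $H^1(F,\cO_{Y_+})$ also lets us identify $\cL$ and $\cL'$ compatibly modulo each $t^m$. Let $\mathcal M$ and $\mathcal M'$ be their direct images on $\cX$ and $\cX'$. We may assume that the higher direct images vanish. Taking sections, we obtain an isomorphism of $\C[\![t]\!]$-algebras $\widehat\cO_{\cX,x}\cong\widehat\cO_{\cX',0}$, under which the completions of $\mathcal M$ and $\mathcal M'$ are isomorphic.

\emph{Step 3: convergence.} Choose presentations of the two local rings and the two modules. A map of germs over $\Delta$, together with a compatible map of modules, is then a solution of a finite system of analytic equations. Artin's theorem \cite{A} approximates our formal solution to second order by a convergent one. The resulting map of germs is an isomorphism. The map of modules is surjective by Nakayama's lemma, and so is an isomorphism, both modules being torsion-free of rank one.

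In particular, the fibres of $\cX'$ over $t\ne0$ are smooth near the vertex. Hence $\gamma^*\fY_{\pm C}\to\cX'$ are isomorphisms in codimension one there. The bundle $\cL'$ is ample on $\gamma^*\fY_C$, and its strict transform on $\gamma^*\fY_{-C}$ is antiample. Therefore $\cY_\pm$ and $\gamma^*\fY_{\pm C}$ are both equal to $\Proj\bigoplus_{m\ge0}\mathcal M^{[\pm m]}$, where brackets denote reflexive powers.
\end{proof}

\subsection{Transport on Fibres and on the Springer Sheaf}

\begin{theorem}\label{thm:conjugation}
For every symplectic flop and every $x\in X$, there is an antiholomorphic diffeomorphism $j_x$ from a neighbourhood of $F_x^+$ in $Y_+$ to a neighbourhood of $F_x^-$ in $Y_-$ such that $j_x(F_x^+)=F_x^-$ and $\Phi_x=(j_x)_*$. In particular, for every closed irreducible subvariety $Z\subset F_x^+$,
\begin{equation}\label{eq:sign}
\Phi_x[Z]=(-1)^{\dim Z}\,[j_x(Z)].
\end{equation}
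\end{theorem}
\begin{proof}
Use the model of Proposition \ref{prop:model}, in which $F_x^\pm=F_0^{\pm C}$. The Milnor fibre at $x$ becomes a compact subset of $\fX^\circ\cap\fX_{\gamma(t)}$. By Lemma \ref{lem:compact}, $\Phi_x$ is identified with $\overline\Phi{}^{C,-C}$. We may thus take for $j_x$ the restriction of the map in Theorem \ref{thm:conical}. Formula \eqref{eq:sign} holds because an antiholomorphic isomorphism in complex dimension $m$ multiplies orientations by $(-1)^m$.
\end{proof}

The maps $\pi_\pm$ are semismall \cite{Ka1}. They are locally trivial over each leaf, since Hamiltonian flows on $X$ lift to $Y_\pm$. This gives the coverings $\Sigma_S^\pm$ and the decomposition \eqref{eq:decomposition}, in which $\Q[\Sigma_S^\pm]$ is the restriction to $S$ of $R^{2c(S)}\pi_{\pm*}\Q$.

\begin{theorem}\label{thm:PL}
For every symplectic flop there are unique isomorphisms of coverings $\sigma_S\colon\Sigma_S^+\to\Sigma_S^-$ such that
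\[
\Phi=\bigoplus_S\,(-1)^{c(S)}\,\IC(\sigma_S)\colon\Spr_+\longrightarrow\Spr_-.
\]
\end{theorem}
\begin{proof}
A morphism of semisimple perverse sheaves respects the decomposition by supports. Its component at $S$ is the intermediate extension of the map which it induces on $R^{2c(S)}\pi_{\pm*}\Q|_S$. At $x\in S$, the map $j_x$ matches the components of dimension $c(S)$ of the two fibres. By \eqref{eq:sign}, $\Phi_x$ is $(-1)^{c(S)}$ times this bijection on $H_{2c(S)}$, and hence on the dual bases of $H^{2c(S)}$. The bijections are determined by the stalks of a map of local systems. So they do not depend on the choice of $j_x$, and they form an isomorphism of coverings.
\end{proof}

\begin{remark}
The group $\operatorname{Hom}(\pi_{+*}\Z,\pi_{-*}\Z)$ is free on the top-dimensional components of $Y_+\times_XY_-$. The rational formula therefore also determines transport with coefficients in $\Z$ or in any field.
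\end{remark}

\subsection{Compact Hyperk\"ahler Manifolds}
Let $Y_+$ be a projective irreducible holomorphic symplectic manifold, and $\pi_+\colon Y_+\to X$ a birational contraction of an extremal ray. By \cite{Na1}, the map of Kuranishi spaces $\operatorname{Def}(Y_+)\to\operatorname{Def}(X)$ is finite and surjective, and a general deformation of $\pi_+$ is an isomorphism.

If $\pi_+$ is small, let $Y_-$ be its flop, which is smooth by \cite{Na2}. After base change, a general arc in $\operatorname{Def}(X)$ lifts to both $\operatorname{Def}(Y_\pm)$. If $\pi_+$ contracts a divisor $\mathcal E$, put $Y_-=Y_+$. The map of Kuranishi spaces is then a double cover \cite{M1}, and we take the two lifts of such an arc. In both cases we obtain two simultaneous resolutions, and a parallel transport operator $\Phi\colon H^*(Y_+)\to H^*(Y_-)$.

\begin{cor}\label{cor:compact}
With respect to the decompositions
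\[
H^k(Y_\pm,\Q)=\bigoplus_S IH^{k-2c(S)}\big(\overline S,\Q[\Sigma_S^\pm]\big),
\]
the operator $\Phi$ equals $\bigoplus_S(-1)^{c(S)}\sigma_S$ for isomorphisms of coverings $\sigma_S\colon\Sigma_S^+\to\Sigma_S^-$.
\end{cor}
\begin{proof}
It suffices to check Definition \ref{def:flop}. In the small case, $H^2(Y_\pm)=H^2(X^\reg)$ and transport is the identity over $X^\reg$. It therefore takes an ample class to its strict transform, which is antiample over $X$. In the divisorial case, $-\mathcal E$ is ample over $X$, and $\Phi[\mathcal E]=-[\mathcal E]$ by \cite{M1}.
\end{proof}

\section{Components of fibres and cactus relations}

\subsection{Leading Terms}

\begin{prop}\label{prop:leading}
Consider a symplectic flop of $X$ and a projective closed subset $G\subset X$. The preimages $\pi_\pm^{-1}(G)$ have the same dimension $d$. Let $B^\pm$ be their sets of $d$-dimensional components. There is a bijection $\xi\colon B^+\to B^-$ such that $\pi_-(\xi Z)=\pi_+(Z)$ and
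\[
\Phi[Z]\in(-1)^{d-\dim\pi_+(Z)}[\xi Z]+\sum_{\pi_-(Z')\subsetneq\pi_+(Z)}\Z\,[Z'].
\]
\end{prop}
\begin{proof}
Since $\Phi$ is an isomorphism of complexes on $X$, it identifies the Borel--Moore homology of $\pi_\pm^{-1}(A)$ for every locally closed $A\subset X$. These identifications are compatible with direct images from closed subsets and with restriction to open subsets. Taking $A=G$ shows that the dimensions agree.

Let $A\subset G$ be closed and irreducible. The group $H_{2d}(\pi_\pm^{-1}A)$ has as a basis those $Z\in B^\pm$ whose image lies in $A$. Put $m=d-\dim A$. Choose a smooth dense open subset $U\subset A$ over which both maps are topological fibre bundles, and let $y\in U$. The fibres $F_y^\pm$ have dimension at most $m$, so
\[
H^{BM}_{2d}(\pi_\pm^{-1}U)=H_{2m}(F_y^\pm)^{\pi_1(U)}.
\]
Shrinking $U$, we may assume that restriction kills the components whose image is smaller than $A$. It takes the components with image $A$ bijectively to the sums over the $\pi_1(U)$-orbits of $m$-dimensional components of $F_y^\pm$.

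By \eqref{eq:sign}, $(-1)^m\Phi_y$ matches the $m$-dimensional components of $F_y^+$ with those of $F_y^-$. It commutes with monodromy, so it also matches the orbits. This defines $\xi$ on the components with image $A$, and proves the formula for them.
\end{proof}

Now let $X$ be conical and fix $x\in X$. Let $B(C)$ be the set of components of $F_x^C$ of maximal dimension $d$. It is a basis of $H_{2d}(F_x^C)$.

\begin{theorem}\label{thm:components}
For each face $\ff$ of $C$, with contraction $p\colon Y_C\to Y_\ff$, there is a bijection $\xi^{C,C^\ff}\colon B(C)\to B(C^\ff)$ preserving images in $Y_\ff$, such that
\[
\Phi_x^{C,C^\ff}[Z]=(-1)^{d-\dim p(Z)}\,[\xi^{C,C^\ff}Z]
\]
modulo components whose image is strictly contained in $p(Z)$. For the opposite chamber there is no error term:
\[
\Phi_x^{C,-C}[Z]=(-1)^d\,[\xi^{C,-C}Z].
\]
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:leading} to the flop of Lemma \ref{lem:face}, taking for $G$ the fibre of $Y_\ff$ over $x$. For the smallest face we have $Y_\ff=X$, and $G$ is a point.
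\end{proof}

\subsection{The Relations}

\begin{theorem}\label{thm:cactus}
Let $\fe$ and $\ff$ be faces of $C$ with $\fe\subset\overline\ff$, and put $D=C^\ff$.
\begin{enumerate}
\item We have $\xi^{D,C}\,\xi^{C,D}=\operatorname{id}$.
\item We have $\xi^{D,D^\fe}\,\xi^{C,D}=\xi^{C^\fe,D^\fe}\,\xi^{C,C^\fe}$.
\item If $D$ and $C^\fe$ are opposite through some face, then $\xi^{D,C^\fe}\,\xi^{C,D}=\xi^{C,C^\fe}$.
\end{enumerate}
\end{theorem}

\noindent
In (2), the chambers $C^\fe$ and $D^\fe$ are opposite through the face which lies opposite to $\ff$ through $\fe$.

\begin{proof}
Part (1) follows by comparing leading terms in $\Phi^{D,C}\Phi^{C,D}=\operatorname{id}$.

For a matrix indexed by two finite sets, call a bijection between them a \emph{matching} if all the corresponding entries are nonzero. Then $\xi^{C,D}$ is the only matching of $\Phi_x^{C,D}$. Indeed, a matching can only shrink the image of a component in $Y_\ff$. The sum of the dimensions of these images is the same for $B(C)$ and $B(D)$, so a matching preserves images. Theorem \ref{thm:components} then leaves only one choice. The same holds for every pair of chambers opposite through a face.

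All the chambers in the statement contain $\fe$ in their closure, so the transports between them are defined over $Y_\fe$. Group the components by their image in $Y_\fe$. As in the proof of Proposition \ref{prop:leading}, each transport is then block triangular with invertible diagonal blocks. Write $\operatorname{gr}\Phi$ for its block diagonal part. These matrices again satisfy \eqref{eq:cocycle}. Every matching of $\Phi$ lies in the diagonal blocks, so $\Phi$ and $\operatorname{gr}\Phi$ have the same matchings.

By Theorem \ref{thm:components}, $\operatorname{gr}\Phi^{C,C^\fe}$ and $\operatorname{gr}\Phi^{D,D^\fe}$ are signed permutation matrices. Each side of
\[
\operatorname{gr}\Phi^{D,D^\fe}\,\operatorname{gr}\Phi^{C,D}
=\operatorname{gr}\Phi^{C^\fe,D^\fe}\,\operatorname{gr}\Phi^{C,C^\fe}
\]
therefore has a unique matching, and comparing the two gives (2). Likewise, the equation $\operatorname{gr}\Phi^{C,D}=\operatorname{gr}\Phi^{C^\fe,D}\,\operatorname{gr}\Phi^{C,C^\fe}$ gives $\xi^{C,D}=\xi^{C^\fe,D}\,\xi^{C,C^\fe}$. Together with (1), this is (3).
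\end{proof}

\begin{cor}
Suppose that $\mathcal A$ is the set of reflecting hyperplanes of $W$. Then the cactus group of $W$ acts on $B(C)$. The generator attached to a set $\Lambda$ of simple reflections acts by the leading term of the longest element $w_\Lambda$ of the subgroup generated by $\Lambda$.
\end{cor}
\begin{proof}
The faces of $C$ correspond to the subsets $\Lambda$, with $C^\ff=w_\Lambda C$. Identify all the sets $B(wC)$ by means of $W$. Theorem \ref{thm:cactus} becomes the list of defining relations of the cactus group: $\xi_\Lambda^2=1$; $\xi_{\Lambda'}\xi_\Lambda=\xi_{w_{\Lambda'}\Lambda w_{\Lambda'}}\xi_{\Lambda'}$ for $\Lambda\subset\Lambda'$; and $\xi_{\Lambda\cup\Lambda'}=\xi_{\Lambda'}\xi_\Lambda$ for disjoint commuting subsets.
\end{proof}

\section{Examples and a question}

\begin{example}
For a Kleinian singularity, the top homology of the exceptional fibre is the root lattice, and the components are the simple roots. Theorem \ref{thm:components} says that $-w_0$ permutes them. Type $A_2$ shows that the bijections $\sigma_S$ cannot be left out of Theorem \ref{thm:PL}. More generally, on the top homology of a Springer fibre of dimension $d$, the operator $(-1)^dw_0$ permutes the components.
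\end{example}

\begin{example}
For the Hilbert--Chow morphism $\operatorname{Hilb}^n(\C^2)\to\operatorname{Sym}^n(\C^2)$ with $n\geq 2$, the group $W$ has order two. Leaves are indexed by partitions of $n$, and all fibres are irreducible. The generator of $W$ thus acts by $(-1)^{n-k}$ on the summand belonging to a partition with $k$ parts.
\end{example}

\begin{example}
Let $Y\to X$ be O'Grady's ten-dimensional resolution of a moduli space of sheaves on a K3 surface. The singular locus of $X$ is $\operatorname{Sym}^2M$, where $M$ is a fourfold of $K3^{[2]}$ type. The fibre is a three-dimensional quadric over the diagonal, and a line over the other singular points \cite{LS}. Hence
\[
H^*(Y,\Q)=IH^*(X)\oplus H^{*-2}(\operatorname{Sym}^2M)\oplus H^{*-6}(M).
\]
By Corollary \ref{cor:compact}, the monodromy involution acts on these summands by $1$, $-1$ and $-1$. Since $\chi(Y)=176904$ and $\chi(M)=324$, its trace is
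\[
176904-2\,(52650+324)=70956.
\]

This can be checked independently. As a module over the Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}_{26}$, the cohomology is $V_{(5)}\oplus V_{(2,2)}$ by \cite{GKLR}. The involution acts on this algebra through a reflection in $\mathrm O_{26}$. By Schur's lemma it agrees, up to a sign on each summand, with the action of that reflection on traceless tensors. The reflection has trace $98280$ on $V_{(5)}$ and $27324$ on $V_{(2,2)}$, and indeed
\[
98280-27324=70956.
\]
The formula thus also shows that the sign on $V_{(2,2)}$ is negative.
\end{example}

\begin{remark}
Bellamy asked when the multiplicity spaces of the Springer sheaf are irreducible under $W$; see \cite[\S4.3]{MN}. Theorem \ref{thm:PL} gives a necessary condition when $-1\in W$. The multiplicity space of $\IC(S,\Q)$ has a basis indexed by the connected components of $\Sigma_S$, on which $-1$ acts as $(-1)^{c(S)}\sigma_S$. If this space is irreducible, then $\sigma_S$ preserves every connected component, and $-1$ acts by the scalar $(-1)^{c(S)}$.
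\end{remark}

Our proof does not give a combinatorial rule for the bijections $\sigma_S$ and $\xi$. Wall-crossing functors for quantizations produce bijections between simple modules, and characteristic cycles relate modules to components.

\begin{question}
Do the bijections of Theorem \ref{thm:components} correspond to the wall-crossing bijections of \cite{Lo}, after passing to suitable leading terms of characteristic cycles?
\end{question}

\begin{thebibliography}{GKLR}

\bibitem[A]{A} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968).

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky, \emph{Canonical bases for the quantum group of type $A_r$ and piecewise-linear combinatorics}, Duke Math. J. \textbf{82} (1996).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

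\bibitem[Fl]{Fl} H. Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. \textbf{94} (1988).

\bibitem[GKLR]{GKLR} M. Green, Y.-J. Kim, R. Laza and C. Robles, \emph{The LLV decomposition of hyper-K\"ahler cohomology}, Math. Ann. \textbf{382} (2022).

\bibitem[HK]{HK} A. Henriques and J. Kamnitzer, \emph{Crystals and coboundary categories}, Duke Math. J. \textbf{132} (2006).

\bibitem[Ho]{Ho} R. Hotta, \emph{A local formula for Springer's representation}, in Algebraic Groups and Related Topics, Adv. Stud. Pure Math. \textbf{6} (1985).

\bibitem[Hu]{Hu} D. Huybrechts, \emph{The K\"ahler cone of a compact hyperk\"ahler manifold}, Math. Ann. \textbf{326} (2003).

\bibitem[Ka1]{Ka1} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

\bibitem[Ka2]{Ka2} D. Kaledin, \emph{On the coordinate ring of a projective Poisson scheme}, Math. Res. Lett. \textbf{13} (2006).

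\bibitem[KV]{KV} D. Kaledin and M. Verbitsky, \emph{Period map for non-compact holomorphically symplectic manifolds}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{A topological approach to Springer's representations}, Adv. Math. \textbf{38} (1980).

\bibitem[Ko]{Ko} R. Kotani, \emph{Principal twistor models and asymptotic hyperk\"ahler metrics}, arXiv:2603.03923.

\bibitem[Kr]{Kr} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989).

\bibitem[LS]{LS} M. Lehn and C. Sorger, \emph{La singularit\'e de O'Grady}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Lo]{Lo} I. Losev, \emph{Cacti and cells}, arXiv:1506.04400.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Action of longest element on a Hecke algebra cell module}, arXiv:1406.0452.

\bibitem[M1]{M1} E. Markman, \emph{Modular Galois covers associated to symplectic resolutions of singularities}, J. Reine Angew. Math. \textbf{644} (2010).

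\bibitem[M2]{M2} E. Markman, \emph{Prime exceptional divisors on holomorphic symplectic varieties and monodromy-reflections}, arXiv:0912.4981.

\bibitem[MN]{MN} K. McGerty and T. Nevins, \emph{Springer theory for symplectic Galois groups}, arXiv preprint, April 2019.

\bibitem[Nak]{Nak} H. Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. \textbf{76} (1994).

\bibitem[Na1]{Na1} Y. Namikawa, \emph{Deformation theory of singular symplectic $n$-folds}, Math. Ann. \textbf{319} (2001).

\bibitem[Na2]{Na2} Y. Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. Reine Angew. Math. \textbf{599} (2006).

\bibitem[Na3]{Na3} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. \textbf{156} (2011); part II, Kyoto J. Math. \textbf{50} (2010).

\bibitem[Na4]{Na4} Y. Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015).

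\bibitem[NO]{NO} Y. Namikawa and Y. Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv preprint, March 2025.

\bibitem[O]{O} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[St]{St} J. Stembridge, \emph{Canonical bases and self-evacuating tableaux}, Duke Math. J. \textbf{82} (1996).

\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H. Guenancia, arXiv:2606.02401.

\end{thebibliography}

\end{document}
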